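# On the two-point problem for ideal fluids: Euler flows on the torus with prescribed endpoint outside a small disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an area-preserving diffeomorphism of the flat two-torus, isotopic to the identity. Shnirelman asked whether $f$ is the time-one map of a smooth solution of the unforced Euler equations. We show that for generic $f$ this holds outside any prescribed non-empty open set, however small. For every $f$ it holds there up to an arbitrarily small error in $C^k$. In particular, the interior of the image of the hydrodynamical exponential map is dense in the uniform topology. The fluid is stirred by vortices in a small disc. We solve a problem for forces in a discrete network joining these vortices, and then realise its solution by a single fast dipole, so that no external force remains.

## 1. Introduction

Consider an ideal incompressible fluid on $\mathbb T=\mathbb C/(\mathbb Z+i\mathbb Z)$. Its configuration space is the identity component $\mathcal D$ of the group of smooth area-preserving diffeomorphisms, with the $C^\infty$ topology. Every smooth divergence-free field $u_0$ generates a global smooth solution of
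$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0 .$$
We call its flow $\varphi_t$, with $\varphi_0=\mathrm{Id}$, an *Euler flow*. By Arnold [3], Euler flows are the geodesics of the kinetic energy metric on $\mathcal D$, and we write $\exp(u_0)=\varphi_1$.

Shnirelman's inequality [22, 23] shows that configurations of a cube of dimension at least three can be joined by short paths. Schiffer and Zizza proved its sharp form [20] and a version for irregular planar flows [21]. These paths are driven by external forces. The question behind them is whether the fluid can perform the motion by itself.

**Problem 1.1 (Shnirelman [22]).** Is every $f\in\mathcal D$ the endpoint of an Euler flow?

This is the *two-point problem*, or weak hydrodynamical Hopf–Rinow problem; see [7, Open Question 1]. The answer is positive near the identity [9]. The exponential map is Fredholm [10], and is a covering over an open set of infinite diameter [17]. A positive answer was once announced in a lecture by Shnirelman, but Drivas, Heslin and Misiołek [8] record the problem on $\mathbb T$ as open.

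We show that, generically, any obstruction can be confined to an arbitrarily small set, chosen in advance.

**Theorem 1.2.** *Let $O\subset\mathbb T$ be open and non-empty. There is an open dense set $\mathcal G_O\subset\mathcal D$ such that for every $f\in\mathcal G_O$ there is an Euler flow with*
$$\varphi_1=f\quad\text{on }\mathbb T\setminus O .$$

The main step is an approximation theorem for whole paths, with no genericity assumption. By an *isotopy* we mean a smooth path $(\psi_t)_{t\in[0,1]}$ in $\mathcal D$ with $\psi_0=\mathrm{Id}$ whose spatial mean velocity is constant in time. Euler flows have this property. Every $f\in\mathcal D$ is the endpoint of an isotopy, since the mean velocity can be corrected by a loop of translations.

**Theorem 1.3.** *Let $\psi_t$ be an isotopy, $O\subset\mathbb T$ open and non-empty, $k\in\mathbb N$ and $\delta>0$. There is an Euler flow, with initial vorticity supported in $O$, such that*
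$$\sup_{0\le t\le1}\|\varphi_t-\psi_t\|_{C^k(\mathbb T\setminus O)}<\delta .$$

**Corollary 1.4.**

1. *For $f$ in a dense $G_\delta$ subset of $\mathcal D$, the conclusion of Theorem 1.2 holds for all non-empty open sets $O$.*
2. *Every isotopy is a uniform limit on $[0,1]\times\mathbb T$ of Euler flows. The interior of the image of $\exp$ is uniformly dense in $\mathcal D$.*
3. *Let $v$ be a smooth divergence-free field, $f\in\mathcal D$, $O$ open and non-empty, and $\delta>0$. There is an initial velocity with the same vorticity as $v$ outside $O$ whose Euler flow is uniformly $\delta$-close to $f$ at some time $T<\delta$.*

These results do not settle Problem 1.1. The set $O$ must be non-empty, exact equality is obtained only for generic $f$, and we have no bound on the length of the geodesics.

**Outline.** Section 2 explains the construction. Section 3 produces the motion outside $O$ by vortices with prescribed paths. Section 4 solves the network problem that holds them on these paths, and Section 5 replaces the network by a dipole. Section 6 returns to smooth solutions and proves Theorem 1.3. Section 7 proves Theorem 1.2 and Corollary 1.4.

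## 2. Key ideas & comparison to other approaches

### 2.1. Stirring from a small disc

If the initial vorticity is supported in $O$, the remaining fluid is irrotational at all times. Nevertheless, rapidly oscillating irrotational fields cause a drift given by their Lie brackets, and these brackets approximate every Hamiltonian field. So finitely many point vortices in a small moving disc can produce any motion of the outer fluid, provided that we can prescribe their paths.

### 2.2. A network of lanes

Prescribed paths require forces. We regard the vortices as vertices of a graph, whose edges we call *lanes*, and write the forces as a sum of repulsions along lanes. Three additional vortices, circling rapidly around the others, make this possible.

The repulsions are then produced by one tiny, fast vortex dipole. It flies along a lane, is deflected by the vortex at its end, and transfers impulse to that vortex. A nearly head-on collision can deflect it by any angle. Hence the intermediate value theorem lets us encode an arbitrarily long itinerary in its initial direction.

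### 2.3. Differences to previous approaches

Brenier [4] solves the two-point problem in a class of generalised flows. Tao [25] obtains a dense set of flows after adding dimensions and changing the metric. Our flows are smooth and live on the given flat torus.

The closest results come from control theory. Glass and Horsin [11] move a material curve approximately to a given position using boundary controls, potential flows and Runge approximation. Point vortices have been steered by one vortex with prescribed path [6] and by boundary controls [1]. Here the whole flow map outside $O$ is prescribed, and only the initial velocity is chosen.

Several tools are classical:

- the generation of brackets by oscillations [13];
- the density of products of gradients of harmonic functions [5];
- the duality between stresses and infinitesimal motions of frameworks [19];
- the integrability of three vortices [2];
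- shooting arguments of Ważewski type;
- the confinement of concentrated vorticity [12, 15].

As in [20], a discrete network mediates between the prescribed configuration and the flow. Ours carries forces rather than mass.

### 2.4. Open problems

**Open Problem 1.** Is Theorem 1.2 true with $\mathcal G_O=\mathcal D$?

**Open Problem 2.** Is there an analogue of Theorem 1.3 in dimension three?

### General notation

We write $a\cdot b=\operatorname{Re}(a\bar b)$ and $\nabla^\perp=i\nabla$. The Green function $G$ is even and satisfies $\Delta G=\delta_0-1$. Near the origin,
$$G=\tfrac1{2\pi}\log|z|+G_0,\qquad G_0\text{ smooth},\qquad \Delta G_0=-1 .$$
The kernel $K=\nabla^\perp G$ is odd and harmonic away from the origin, with singular part $K_0(z)=i/(2\pi\bar z)$. The mean-free velocity with vorticity $\omega$ is $K*\omega$.

For point vortices at $x=(x_1,\dots,x_M)$ with strengths $\Gamma_a$ put
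$$V_a(x)=\sum_{b\ne a}\Gamma_bK(x_a-x_b),\qquad H(x)=\sum_{a<b}\Gamma_a\Gamma_bG(x_a-x_b).$$
The point vortex system $\dot x=V(x)$ conserves $H$. Moreover $\Gamma_aV_a=i\nabla_aH$ and $\sum_a\Gamma_aV_a=0$.

## 3. Stirring by prescribed vortices

Fix $\psi_t,O,k,\delta$ as in Theorem 1.3. By Galilean invariance we may assume that the velocity of $\psi_t$ has mean zero, and so equals $\nabla^\perp h_t$. Choose $x_0\in O$, put $c(t)=\psi_t(x_0)$, and choose $0<\rho<1/100$ with
$$\operatorname{dist}(\psi_t(x),c(t))\ge4\rho\qquad\text{for }x\notin O,\ t\in[0,1].$$
We may assume $\delta<\rho$. Let $\chi(t,x)$ be a smooth cutoff which vanishes on $B_{2\rho}(c(t))$ and equals $1$ outside $B_{3\rho}(c(t))$.

Call a field $u$, smooth in space outside $B_{2\rho}(c(t))$, *good* if the flow of $\chi u$ satisfies the estimate of Theorem 1.3. Its trajectories from $\mathbb T\setminus O$ then stay at distance greater than $3\rho$ from $c(t)$, so they are trajectories of $u$. Our task is to find a good Euler solution.

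**Lemma 3.1 (Averaging).**

(a) *Let $v_n,v$ be time-dependent fields on $\mathbb T$, bounded in every spatial $C^m$ norm uniformly in $n$ and $t$. If $\int_0^t(v_n-v)\,ds\to0$ uniformly, then the flows of $v_n$ converge to that of $v$ in $C^\infty$, uniformly in $t$.*

(b) *The same conclusion holds for*
$$v_n=\sum_{l=1}^N\sqrt{2ln}\,\big(X_l\cos(lnt)+Y_l\sin(lnt)\big),\qquad v=\sum_{l=1}^N(DY_l\,X_l-DX_l\,Y_l),$$
*where $X_l,Y_l$ are smooth time-dependent fields.*

*Proof.* (a) By interpolation, $g_n=\int_0^t(v_n-v)\,ds$ tends to zero in every $C^m$. The substitution $x=y+g_n(t,y)$ turns $\dot x=v_n(t,x)$ into
$$(I+Dg_n)\dot y=v(t,y)+v_n(t,y+g_n)-v_n(t,y).$$
The resulting field converges to $v$ in every $C^m$.

(b) Make the same substitution with
$$g_n=\sum_l\sqrt{2/(ln)}\,\big(X_l\sin(lnt)-Y_l\cos(lnt)\big).$$
It gives $\dot y=Dv_n\,g_n+O(n^{-1/2})$ in every $C^m$. The field $Dv_n\,g_n$ equals $v$ plus bounded terms oscillating at non-zero multiples of the frequency $n$. Now apply (a). ∎

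Thus goodness is preserved under approximation of $\chi u$ in the sense of (a). We use this repeatedly.

Let $\mathcal A$ be the algebra of elliptic functions on $\mathbb T$ with no pole other than $0$. It is spanned by $1$ and the derivatives $\wp^{(m)}$, $m\ge0$, of the Weierstrass function. Write $\{\alpha,\beta\}=\nabla^\perp\alpha\cdot\nabla\beta$.

**Lemma 3.2.** *The brackets $\{\alpha,\beta\}$ with $\alpha,\beta\in\operatorname{Re}\mathcal A$ span a dense subspace of $C^\infty(\mathbb T\setminus B_\rho(0))$.*

*Proof.* We have $\{\operatorname{Re}P,\operatorname{Re}Q\}=\operatorname{Im}(P'\,\overline{Q'})$. So it suffices to show that the products $P'\,\overline{Q'}$, with $P,Q\in\mathcal A$, have dense complex span.

Let $z_0\notin B_\rho(0)$ be represented with $|z_0|\le1$, and take an integer $m>2/\rho$. By Abel's theorem there is $P\in\mathcal A$ with divisor
$$(z_0)+m\,(-z_0/m)-(m+1)\,(0).$$
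Its only zero outside $B_{\rho/2}(0)$ is the simple zero $z_0$. Consequently, every smooth function supported sufficiently near $z_0$ equals $|P'|^2g(P)$ on $\mathbb T\setminus B_\rho(0)$, for some $g\in C_c^\infty(\mathbb C)$.

Approximate $g$ in $C^\infty_{\rm loc}$ by polynomials in $w,\bar w$. The monomial $w^a\bar w^b$ gives a multiple of $(P^{a+1})'\,\overline{(P^{b+1})'}$. A partition of unity finishes the proof. ∎

**Proposition 3.3.** *There are non-zero strengths $\Gamma_j$ and smooth curves $\xi_j(t)\in B_{\rho/4}(0)\setminus\{0\}$, distinct at each time, such that*
$$\sum_j\Gamma_j=0,\qquad\sum_j\Gamma_j\xi_j(t)=0,$$
*and the field $\sum_j\Gamma_jK(x-c(t)-\xi_j(t))$ is good.*

*Proof.* By Lemma 3.2 and a partition of unity in time, we can approximate $h_t(c(t)+z)$ in $C^{k+2}(\mathbb T\setminus B_\rho(0))$, uniformly in $t$, by a finite sum $\sum_l\{\alpha_l,\beta_l\}$. Here $\alpha_l,\beta_l$ are smooth curves in a finite-dimensional subspace of $\operatorname{Re}\mathcal A$. For a close approximation, the Hamiltonian field of this sum, centred at $c(t)$, is good.

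Apply Lemma 3.1(b) to $X_l=\chi\nabla^\perp\alpha_l(t,x-c(t))$ and $Y_l=\chi\nabla^\perp\beta_l(t,x-c(t))$. Outside $\overline{B_{3\rho}(c(t))}$ the limit field is the good field just found. Fixing a large $n$, we obtain a good field $\nabla^\perp\alpha(t,x-c(t))$, where $\alpha$ is a smooth curve in the same finite-dimensional space.

Since $\partial_z^2G=-\wp/(4\pi)+\text{const}$ away from $0$, the function $\alpha$ is, up to a constant, a combination of derivatives of $G$ of order at least two. Replace all but one differentiation in each term by difference quotients. This approximates $\alpha$ in $C^\infty(\mathbb T\setminus B_\rho(0))$ by
$$\sum_jp_j(t)\cdot\nabla G(z-a_j),\qquad\sum_jp_j(t)=0,$$
with at least two distinct points $a_j\in B_{\rho/8}(0)$. After a small common shift, no $a_j$ is zero. By Sard's theorem, adding a small generic constant vector from $\{\sum_jp_j=0\}$ makes every $p_j(t)$ nowhere zero.

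Finally, replace the $j$-th term by a vortex of strength $\Gamma$ at $a_j-p_j(t)/\Gamma$ and one of strength $-\Gamma$ at $a_j$. For large $\Gamma$, all the assertions hold. ∎

## 4. The discrete problem and its solution

All vortices will lie in a small disc, so we use planar coordinates. A *lane* is a pair $e=\{a,b\}$ of vortices. We write
$$|e|=|x_a-x_b|,\qquad\Phi_e(x)=\nabla_x\log|x_a-x_b|\in\mathbb C^M .$$
Thus $\Phi_e$ is a repulsion along the lane. The lane is *free* if its segment contains no third vortex. This is an open condition.

A lane that is not free splits into consecutive free lanes, and its $\Phi_e$ is a positive combination of theirs. In particular, the free lanes always form a connected graph.

Given $\gamma>0$, put $\kappa=\gamma^2/(2\pi)$ and define the field $W_e$ by
$$(W_e)_a=V_a+\frac{i\kappa}{\Gamma_a}(\Phi_e)_a .$$

**Definition 4.1.** A *switched motion* is a continuous collision-free path $y:[0,1]\to\mathbb C^M$ with a finite partition of $[0,1]$ into closed intervals, such that on each of them $\dot y=W_e(y)$ for one lane $e$ which is free throughout that interval.

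**Proposition 4.2.** *Let $\varepsilon_0>0$. There are $\gamma$, strengths with $0<|\Gamma_a|\le\varepsilon_0\gamma$ and $\sum_a\Gamma_a=0$, and a switched motion with $y_a(t)\in B_\rho(c(t))$, such that $\sum_a\Gamma_aK(x-y_a(t))$ is good.*

*Proof.* **Step 1: the guards.** To the vortices of Proposition 3.3 add one of strength $-3\Gamma_*$ at $\xi=0$, and three *guards* of strength $\Gamma_*>0$ at
$$\xi=R\,e^{i(\theta+2\pi l/3)},\qquad l=0,1,2,\qquad R\in[0.6\rho,0.9\rho].$$
All other vortices lie strictly inside the triangle of the guards. Put $x_a=c+\xi_a$. The forces needed to move the vortices along these paths are
$$F_a=-i\Gamma_a(\dot x_a-V_a(x)).$$
They satisfy $\sum_aF_a=0$, because $\sum\Gamma_a=0$ and $\sum\Gamma_a\xi_a=0$. We determine $R(t)$ and $\theta(t)$ by requiring
$$\sum_aF_a\cdot i\xi_a=0,\qquad\sum_aF_a\cdot\xi_a=\kappa .\tag{4.1}$$

The first condition reads
$$\frac12\frac d{dt}\sum_a\Gamma_a|\xi_a|^2=-\frac d{ds}\Big|_{s=0}H(e^{is}\xi).$$
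Hence (4.1) is a system
$$3\Gamma_*R\dot R=b_1(t,R,\theta),\qquad3\Gamma_*R^2\dot\theta=\kappa+b_2(t,R,\theta),\tag{4.2}$$
where $b_1,b_2$ are smooth, periodic in $\theta$ and independent of $\kappa$.

We claim that the $\theta$-mean of $b_1$ does not depend on $\Gamma_*$ or $R$. Only $G_0$ contributes to the derivative of $H(e^{is}\xi)$. Rotating the guards gives a $\theta$-derivative, whose mean is zero. Rotating the old vortices involves the $G_0$-potential of the four new ones. The $\theta$-mean of that potential is constant in space, since $\Delta G_0$ is constant. This proves the claim.

If $b(t,R,\theta)$ is smooth with zero $\theta$-mean, write $b=\partial_\theta B$ with $B$ periodic. Along solutions of (4.2), for fixed $\Gamma_*$,
$$b=\frac d{dt}\Big(\frac{3\Gamma_*R^2B}{\kappa}\Big)+O(\kappa^{-1}),\qquad\text{so}\qquad\int_0^tb\,ds=O(\kappa^{-1}).\tag{4.3}$$
Start from $R=0.75\rho$. Choose first $\Gamma_*$ large and then $\kappa$ large. By the claim and (4.3), $R$ stays in the required range on $[0,1]$.

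Outside $B_\rho(c(t))$, the velocity of the four new vortices has zero $\theta$-mean, by the mean value property of $K$. By (4.3) and Lemma 3.1(a), the total field is good for large $\kappa$.

**Step 2: decomposition into lanes.** Call a force system *balanced* if it is orthogonal to the infinitesimal rigid motions. Every $\Phi_e$ is balanced, and so is $F(t)$. By (4.2),
$$F/\kappa=F^0+O(\kappa^{-1}),$$
where $F^0_a=\xi_a/(3R^2)$ for the guards and $F^0_a=0$ otherwise. Note that $F^0$ is the average of $\Phi_e$ over the three sides of the triangle.

We claim that there is $c_0>0$ such that, for all $(t,R,\theta)$, every balanced system within distance $c_0$ of $F^0$ lies in the convex cone generated by the $\Phi_e$. Otherwise, separation and compactness give a configuration and a balanced unit vector $\eta$ with
$$\Phi_e\cdot\eta\le0\quad\text{for all }e,\qquad F^0\cdot\eta\ge0 .$$
Then $\Phi_e\cdot\eta=0$ for the three sides. After subtracting a rigid motion, $\eta$ vanishes at the guards. Every other vortex $a$ then satisfies $\eta_a\cdot(x_a-x_g)\le0$ for all three guards $g$. Since $x_a$ is inside the triangle, $\eta_a=0$. So the original $\eta$ was rigid, a contradiction.

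Fix $\kappa$ so large that $F(t)$ always lies in the interior of the cone, relative to the balanced systems, and that $|\Gamma_a|\le\varepsilon_0\gamma$. At any time $t_0$ the free lanes generate the same cone. Thus they span the balanced systems, and $F(t_0)$ is a combination of them with strictly positive coefficients. This representation extends smoothly to nearby times. A partition of unity gives
$$F(t)=\sum_e\lambda_e(t)\Phi_e(x(t)),$$
with smooth $\lambda_e\ge0$ such that $e$ is free at all times in $\operatorname{supp}\lambda_e$. Since $\Phi_e\cdot\xi=1$, (4.1) gives $\sum_e\lambda_e=\kappa$. Therefore
$$\dot x=\sum_e\frac{\lambda_e(t)}\kappa W_e(x).$$

**Step 3: switching.** Divide $[0,1]$ into $n$ equal intervals. On an interval starting at $t'$, use each field $W_e$ in turn for the fraction $\lambda_e(t')/\kappa$ of the time. The substitution in Lemma 3.1(a) shows that the resulting solutions, started at $x(0)$, converge uniformly to $x$.

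For large $n$, each lane is free while in use, by compactness of $\operatorname{supp}\lambda_e$. The vortices stay in $B_\rho(c(t))$, and their field remains good. ∎

## 5. Construction of the dipole orbit

We call the vortices of a switched motion *targets*, and add two vortices $z_\pm$ of strengths $\pm\gamma$.

**Proposition 5.1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Let $y$ be a switched motion with $0<|\Gamma_a|\le\varepsilon_0\gamma$ and $y_a(t)\in B_\rho(c(t))$. For all small $d>0$ there is a collision-free solution $(x,z_+,z_-)$ of the point vortex system on $[0,1]$ such that, uniformly as $d\to0$,*
$$x\to y,\qquad z_+-z_-\to0,\qquad\operatorname{dist}\big(z_\pm,\operatorname{conv}\{y_a(t)\}\big)\to0 .$$

### 5.1. Setup

Throughout this section the configuration $x$ stays in a small neighbourhood of the path $y$; this is verified in Section 5.4. Implicit constants may depend on $y$ and the strengths, but not on $d$. Put
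$$w=z_+-z_-,\qquad m=\tfrac12(z_++z_-),\qquad\nu=-iw/|w|,$$
and $D_a=K(z_+-x_a)-K(z_--x_a)$. The equations of motion are
$$\begin{aligned}\dot x_a&=V_a(x)-\gamma D_a,\qquad\dot w=\sum_a\Gamma_aD_a,\\ \dot m&=-\gamma K(w)+\tfrac12\sum_a\Gamma_a\big(K(z_+-x_a)+K(z_--x_a)\big).\end{aligned}\tag{5.1}$$
An isolated dipole moves in direction $\nu$ with speed $\gamma/(2\pi|w|)$.

Let $L=d^{-1/2}$ and $r=\min_a|m-x_a|$. The position of target $a$ in the frame of the dipole is
$$q_a=(x_a-m)/w .$$
We say that the dipole *departs from $a$* if $\operatorname{Im}q_a=L$ and $|\operatorname{Re}q_a|\le2$. It *arrives at $b$* when $\operatorname{Im}q_b$ reaches $-L$.

Initially $x=y(0)$, $|w|=d$ and $q_a=iL$ for a target $a$ on the first lane. The angle of $\nu$ is the only free parameter.

The conserved Hamiltonian is
$$H(x)-\gamma^2G(w)+\gamma\sum_a\Gamma_a\big(G(z_+-x_a)-G(z_--x_a)\big).$$
Hence $|w|\asymp d$ as long as $z_\pm$ stay at distance $\gtrsim|w|$ from the targets. More precisely, if $r\ge L|w|/2$, then
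$$|w|=\ell(x)\big(1+O(d^{1/2})\big),\qquad\ell(x):=d\,\exp\frac{H(x)-H(y(0))}\kappa .\tag{5.2}$$
No error accumulates in this formula.

### 5.2. Flights

**Lemma 5.2.** *For $\mu>0$ there is $\alpha>0$ such that the following holds for small $d$. Suppose that all other targets have distance at least $\mu$ from the lane $e=\{a,b\}$, and that the dipole departs from $a$ at an angle in $[-\alpha,\alpha]$ to $x_b-x_a$.*

*Then it arrives at $b$, at a time depending continuously on the data. For the angles $\alpha$ and $-\alpha$, the values of $\operatorname{Re}q_b$ on arrival have opposite signs and size $\asymp1/d$.*

*If $|\operatorname{Re}q_b|\le1$ on arrival, then the duration of the flight, the dipole vector during it, and the displacement of the targets are*
$$\Delta t=\frac{2\pi|e|\ell(x)}\gamma,\qquad w=i\ell(x)\frac{x_b-x_a}{|e|},\qquad\Delta x=V(x)\Delta t,\tag{5.3}$$
*each up to an error $O(d^{3/2})$.*

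*Proof.* While $r\ge L|w|/2$, we have $|D_j|\lesssim d/r^2\lesssim1$ for all targets $j$. Thus (5.1) gives
$$\dot x=O(1),\qquad\dot m=\frac\gamma{2\pi|w|}\big(\nu+O(d^{1/2})\big).$$
Follow the dipole until it arrives, or $\nu$ has turned by $\alpha$, or $r=L|w|/2$. During this time it moves with speed $\asymp1/d$ at an angle at most $3\alpha$ to the lane, while the targets move by $O(d)$.

For small $\alpha$ it stays at distance $\mu/2$ from the other targets. It moves away from $x_a$, and $|q_b|\ge L$. Integration along the path gives
$$\int|D_j|\,dt\lesssim d^2\int_{\mathbb R}\frac{ds}{d+s^2}\lesssim d^{3/2}.$$
So $\log w$ changes by only $O(d^{1/2})$. This excludes the last two alternatives, and the dipole arrives.

On arrival the nearest target is $b$, and
$$\dot q_b=\frac{i\gamma}{2\pi|w|^2}+O(d^{-3/2}).$$
The crossing is therefore transversal, and its time is continuous.

The path is straight up to $O(d^{1/2})$, which gives the assertion about the angles $\pm\alpha$. If $|\operatorname{Re}q_b|\le1$, the path joins points within $O(d^{1/2})$ of $x_a$ and $x_b$. Then (5.3) follows from (5.2) and the integral bound. ∎

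### 5.3. Collisions

**Lemma 5.3.** *There are absolute constants $j_0\in(0,1/10)$ and $\varepsilon_0>0$ such that the following holds when $0<|\Gamma_b|\le\varepsilon_0\gamma$ and $d$ is small.*

*Consider a continuous family of solutions, parametrised by a compact interval, which arrive at $b$ with directions in an arc of length $1$. Suppose that $|\operatorname{Re}q_b|\le j_0$ on arrival, with the values $j_0$ and $-j_0$ at the ends of the interval.*

*Then there is a subinterval on which the dipole departs from $b$ after a time $O(d^{3/2})$, depending continuously on the parameter, and on which the lifted angle of departure varies by more than $6\pi$. No two vortices collide. Between arrival and departure,*
$$\Gamma_b\Delta x_b=\gamma(w_{\rm in}-w_{\rm out})+O(d^{3/2}),\qquad\Delta x_a=O(d^{3/2})\quad(a\ne b).\tag{5.4}$$

*Proof.* **Step 1: the reduced system.** Write $q=q_b=X+iY$ and $\varepsilon=\Gamma_b/\gamma$. Introduce the fast time $d\tau=\gamma\,dt/(2\pi|w|^2)$. We have
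$$z_+-x_b=w(\tfrac12-q),\qquad z_--x_b=-w(\tfrac12+q).$$
For $|q|\le2L$, away from $q=\pm\frac12$, equations (5.1) become
$$\begin{aligned}q'&=i\Big(1-\frac{1+2\varepsilon X}{\frac14-\bar q^2}\Big)+O(d^{3/2}),\\ (\log w)'&=\frac{i\varepsilon}{\frac14-\bar q^2}+O(d^2).\end{aligned}\tag{5.5}$$
The errors come from the other targets and the smooth part of $K$. They contribute $O(d(1+|q|))$ to $\dot x_b-\dot m$ and $O(d)$ to $\dot w$.

The main term in the first equation is $i(1+2\varepsilon X)\nabla J_\varepsilon$, where
$$J_\varepsilon(q)=\frac1{2\varepsilon}\log(1+2\varepsilon X)+\log\Big|\frac{q-\frac12}{q+\frac12}\Big| .$$
We follow each orbit for a fast time $O(L)$, during which $J_\varepsilon$ changes by $O(d)$. For small $\varepsilon_0$ and $d$, it follows that $|J_\varepsilon|\le2j_0$. This keeps $q$ in the strip $|X|<2$ and away from $\pm\frac12$.

In this strip, $Y'\ge\frac12$ when $|Y|\ge2$. So the orbit enters the box $\{|X|,|Y|\le2\}$ through $Y=-2$. It can leave only through $Y=2$, transversally, and it then continues to $Y=L$. Outside the box, $w$ rotates by at most $C|\varepsilon|+o(1)$, with $C$ absolute.

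**Step 2: rotation inside the box.** Consider the unperturbed system at $\varepsilon=0$, with first integral
$$J_0=X+\log\big|(q-\tfrac12)/(q+\tfrac12)\big| .$$
Its only critical points are the saddles $\pm i\sqrt3/2$, at which $(\frac14-\bar q^2)^{-1}=1$. The set $\{J_0=0\}$ is the union of the imaginary axis and the oval
$$X^2+Y^2+\tfrac14=X\coth X,$$
which passes through both saddles and surrounds $\pm\frac12$.

Within the box, this set consists of the saddles and finitely many separatrices. Each separatrix spends a bounded time there outside any given neighbourhood of the saddles. Hence there is $T_0$ such that $\operatorname{Re}(\frac14-\bar q^2)^{-1}$ has average at least $\frac34$ along every orbit segment of duration $T_0$ in this part of the zero set.

By compactness, for sufficiently small $j_0$, $\varepsilon_0$ and $d$, the same holds for our orbits with $\frac12$ in place of $\frac34$. By (5.5), an orbit that spends a fast time $\tau$ in the box rotates $w$ there by an angle of absolute value at least
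$$|\varepsilon|(\tau/2-C)-O(d^2\tau).\tag{5.6}$$

**Step 3: shooting.** For $\varepsilon=0$, the orbits entering with $J_0=\pm j_0$ cross the box in finite time, on opposite sides of the oval. After decreasing $\varepsilon_0$, the two end orbits of our family do the same, in a time bounded by an absolute constant. They rotate $w$ by at most $1$. Between arrival and departure, $\arg(q-\frac12)$ changes by approximately $\pi$ along one of them and $-\pi$ along the other.

Put $A=100/|\varepsilon|$. Suppose that all orbits left the box in fast time less than $A$. The increment of $\arg(q-\frac12)$ would be continuous in the parameter and always close to an odd multiple of $\pi$. This contradicts its values at the ends.

Starting from one end, we therefore find a subinterval on which the time in the box is at most $A$, with equality at its other end. By (5.6), the total rotation at that end exceeds $40$ in absolute value. The departure angle thus varies by more than $6\pi$.

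On this subinterval the total fast time is at most $4L+A$, so the real duration is $O(d^{3/2})$. Finally, (5.1) gives the cancellation
$$\frac d{dt}(\Gamma_bx_b+\gamma w)=\Gamma_bV_b+\gamma\sum_{a\ne b}\Gamma_aD_a=O(1),$$
and $\dot x_a=O(1)$ for $a\ne b$. This proves (5.4). ∎

### 5.4. Proof of Proposition 5.1

Prolong the last piece of $y$ slightly beyond time $1$. We prescribe a finite itinerary. For a piece $[t',t'']$ with lane $e$, the dipole is to fly back and forth along $e$, making
$$\Big\lfloor\int_{t'}^{t''}\frac{\gamma\,dt}{2\pi|e(y(t))|\,\ell(y(t))}\Big\rfloor\asymp\frac1d\tag{5.7}$$
flights. Between pieces we insert a bounded number of flights, along lanes free at the switching time, to reach the next lane. By compactness, all these lanes have a common margin $\mu>0$ at configurations near the corresponding points of $y$.

Suppose that on some parameter interval the dipole has followed the itinerary up to a departure, and that its departure angle varies by more than $6\pi$. This holds initially. Choose a subinterval on which the angle to the next lane stays in $[-\alpha,\alpha]$ and takes both extreme values. By Lemma 5.2, there is a further subinterval on which $\operatorname{Re}q_b$ on arrival stays in $[-j_0,j_0]$ and takes the extreme values at its ends. Lemma 5.3 restores the inductive hypothesis on a smaller interval.

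It remains to track the targets along any orbit following an initial part of the itinerary. In (5.4), assign the term $\gamma w_{\rm in}$ to the incoming flight and $-\gamma w_{\rm out}$ to the outgoing one. This bookkeeping changes the recorded position at any stage by only $O(d)$. By (5.3), a flight from $a$ to $b$ then contributes
$$i\gamma\ell(x)\frac{x_b-x_a}{|e|}=i\kappa(\Phi_e)_b\,\Delta t$$
to $\Gamma_b\Delta x_b$, and the opposite amount to $\Gamma_a\Delta x_a$, up to $O(d^{3/2})$. Each flight is therefore one step
$$(\Delta t,\Delta x)=\frac{2\pi|e|\ell(x)}\gamma\,\big(1,W_e(x)\big)+O(d^{3/2}).$$

Since $\ell(x)/d$ is smooth, positive and independent of $d$, this is an Euler scheme with step $d$ and local error $O(d^{3/2})$. The number (5.7) is the number of steps needed to traverse the given piece of $y$. Rounding and the inserted flights contribute $O(d)$.

By the discrete Gronwall inequality, $(t,x)$ stays within $O(d^{1/2})$ of the corresponding point $(t,y(t))$ of the switched motion. The estimate is uniform over the current parameter interval. For small $d$ it keeps the lanes free with margin $\mu$ and the arrival directions in a short arc, so the induction continues to the end.

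Any parameter in the last interval gives the required solution. Its dipole has size $O(d)$ and stays within $O(d^{1/2})$ of the lanes. ∎

## 6. Back from point vortices to smooth flows

The next lemma is the theorem of Marchioro and Pulvirenti [15]. We include a proof for the torus, using moments as in [12].

**Lemma 6.1.** *Let $x_a(t)$, $0\le t\le1$, be a collision-free point vortex solution with $\sum_a\Gamma_a=0$. For each $r>0$ there is a smooth mean-free Euler solution with vorticity $\sum_a\Gamma_a\omega_a(t)$, where $\omega_a(t)$ is a probability density supported in $B_r(x_a(t))$.*

*Proof.* Initially let $\omega_a$ be a smooth radial density supported in $B_\sigma(x_a(0))$, with $\omega_a\lesssim\sigma^{-2}$. Work up to the first time at which some support reaches a small fixed distance from $x_a(t)$. Constants are independent of $\sigma$.

Lift one density $\omega=\omega_a$ to the plane and place the origin at its centre of mass. Put $m_n=\int|x|^{2n}\omega$. The density is transported by $\Gamma_aK_0*\omega+E$, where $E$ is uniformly Lipschitz and $\int E\omega=0$. Thus $|E(x)|\lesssim|x|+m_1^{1/2}$. The self-interaction conserves $m_1$, so $\dot m_1\lesssim m_1$ and $m_1\lesssim\sigma^2$.

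For $n\ge3$ set
$$N(x,y)=\nabla|x|^{2n}\cdot\big(K_0(x-y)-K_0(x)+DK_0(x)y\big).$$
Since $x\cdot K_0(x)=0$ and $\int y\,\omega=0$, the self-interaction contributes $\Gamma_a\iint N\,\omega\,\omega$ to $\dot m_n$. For $|y|\le|x|$,
$$|N(x,y)+N(y,x)|\lesssim|x|^{2n-4}|y|^2 .$$
If $|y|\le|x|/2$, this follows from Taylor's formula for $N(x,y)$ and the direct bound $|N(y,x)|\lesssim|y|^{2n-3}|x|$. Otherwise it follows from the oddness of $K_0$ and the Lipschitz bound for $\nabla|x|^{2n}$.

Hence $\dot m_n\lesssim m_n+m_1m_{n-2}$, which gives $m_3\lesssim\sigma^4$ and $m_5\lesssim\sigma^6$. The mass outside $B_{\sigma^{1/4}/2}$ is therefore $O(\sigma^{7/2})$.

At a point with $|x|\ge\sigma^{1/4}$, split the convolution at $|y|=|x|/2$ and expand as above. The radial velocity is at most a constant times
$$|x|+\frac{m_1}{|x|^3}+\big(\sigma^{7/2}\|\omega\|_\infty\big)^{1/2}\lesssim|x| .$$
So the supports have radius $O(\sigma^{1/4})$. Their centres solve the point vortex system up to an error $O(\sigma^{1/4})$. By Gronwall's inequality, for small $\sigma$ the argument reaches time $1$ and gives the claim. ∎

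**Proof of Theorem 1.3.** Take $\varepsilon_0$ from Proposition 5.1 and a good switched motion from Proposition 4.2. For small $d$, the solution in Proposition 5.1 lies in $B_{3\rho/2}(c(t))$. Outside $B_{2\rho}(c(t))$ its velocity converges in $C^\infty$, uniformly in time, to that of the switched motion, since the contribution of the dipole tends to zero. Fix $d$ so that this velocity is good.

Apply Lemma 6.1. For small $r$ the smooth Euler solution is good too. Its initial vorticity is supported in $B_{2\rho}(x_0)\subset O$. ∎

## 7. From approximate to exact configurations

We use the following known facts. For a fixed large integer $s$, the exponential map extends to a smooth map from divergence-free $H^s$ fields to the Hilbert manifold $\mathcal D^s$ of area-preserving $H^s$ diffeomorphisms [9]. Its derivative is Fredholm of index zero [10]. Along a finite geodesic segment there are only finitely many conjugate points, that is, times $t$ at which $d\exp(tu_0)$ is not invertible [10, 17]. The last fact also follows from analyticity of $\exp$ [24] and the analytic Fredholm theorem.

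Let $\mathcal I$ be the interior, in $\mathcal D$, of the set of endpoints of smooth Euler flows.

**Lemma 7.1.** *Every endpoint of a smooth Euler flow lies in the $C^\infty$ closure of $\mathcal I$.*

*Proof.* Let $u_0$ be smooth and choose non-conjugate times $t\to1$. Then $\exp(tu_0)\to\exp(u_0)$ in $C^\infty$. By the inverse function theorem, $\exp$ has a smooth local inverse on an $H^s$ neighbourhood of $\exp(tu_0)$.

Let $g$ be a smooth element of this neighbourhood and $v=\exp^{-1}(g)$. We show that $v$ is smooth, by the translation argument of [9]. Put $g_a(x)=g(x+a)-a$. By translation invariance and local uniqueness,
$$v(\cdot+a)=\exp^{-1}(g_a)\qquad\text{for small }a .$$
The right side is a smooth function of $a$ with values in $H^s$. So $v$ is smooth, and $\exp(tu_0)\in\mathcal I$. ∎

**Proof of Theorem 1.2.** Define
$$\mathcal G_O=\{f\in\mathcal D:\ f\circ\mu\in\mathcal I\text{ for some }\mu\in\mathcal D\text{ with }\mu=\mathrm{Id}\text{ outside }O\}.$$
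This set is open, and each of its elements agrees outside $O$ with the endpoint of an Euler flow. We prove that it is dense.

Let $f\in\mathcal D$, and choose concentric discs $B_r\subset B_{2r}\subset O$. By Theorem 1.3 and Lemma 7.1, there are $g_n\in\mathcal I$ such that $f^{-1}\circ g_n\to\mathrm{Id}$ in $C^\infty(\mathbb T\setminus B_r)$. Let $\vartheta$ be a cutoff vanishing near $\overline{B_r}$ and equal to $1$ outside $B_{3r/2}$. For large $n$,
$$\zeta_n=\mathrm{Id}+\vartheta\,(f^{-1}\circ g_n-\mathrm{Id})$$
is a diffeomorphism of $\mathbb T$, and $\zeta_n\to\mathrm{Id}$ in $C^\infty$.

The function $\det D\zeta_n-1$ is supported in $\overline{B_{3r/2}}$, has integral zero, and tends to zero in $C^\infty$. It is therefore the divergence of a field compactly supported in $B_{2r}$ which also tends to zero. Moser's argument [18] gives diffeomorphisms $\zeta_n'\to\mathrm{Id}$, equal to the identity outside $B_{2r}$, such that $\zeta_n\circ\zeta_n'$ preserves area.

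Thus $f_n=f\circ\zeta_n\circ\zeta'_n$ belongs to $\mathcal D$ for large $n$, converges to $f$, and equals $g_n$ outside $B_{2r}$. Taking $\mu=f_n^{-1}\circ g_n$ shows that $f_n\in\mathcal G_O$. ∎

**Proof of Corollary 1.4.** (1) Intersect the sets $\mathcal G_O$ over a countable base of discs and apply Baire's theorem.

(2) Apply Theorem 1.3 to a small disc $B_r$, with an error so small that $\psi_t^{-1}\circ\varphi_t$ moves every point outside $B_r$ by less than $r$. This map sends $\partial B_r$ to a Jordan curve in $B_{2r}$. Since it preserves area, it sends $B_r$ to the region inside that curve. Hence it moves every point by at most $3r$, and $\varphi_t$ is uniformly $O(r)$-close to $\psi_t$. The assertion about $\mathcal I$ follows from Lemma 7.1.

(3) By the proof of (2), applied to a small disc in $O$, there is $u_0$ with vorticity supported in $O$ such that $\exp(u_0)$ is uniformly $\delta/2$-close to $f$. The Euler flow with initial velocity $v+\Lambda u_0$ equals $\exp(u_0+v/\Lambda)$ at time $1/\Lambda$. This converges uniformly to $\exp(u_0)$ as $\Lambda\to\infty$. ∎

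**Remark 7.2.** Genericity enters only because we do not control the size of the neighbourhood supplied by the inverse function theorem in Lemma 7.1. Unlike the Riemannian Hopf–Rinow theorem, our argument uses no minimisation. For the minimising problem see [8, 14], and for the point vortex background see [16].
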